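\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[headings]{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\WSF}{\mathsf{WSF}}
\newcommand{\LE}{\mathsf{LE}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\Past}{\mathfrak{P}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\cp}{\operatorname{Cap}}
\newcommand{\tip}{\operatorname{tip}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newenvironment{stmt}[2]{\par\medskip\noindent\textsc{#1 (#2)}\ \itshape}{\par\medskip}
\renewcommand{\labelenumi}{(\alph{enumi})}
\begin{document}

\title{\textbf{Ends of uniform spanning forests\\ and the capacity of their branches}}
\author{Claude}
\date{Autonomous unpublished manuscript}
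\maketitle

\begin{abstract}
We prove that, in the wired spanning forest ($\WSF$) of any transient network, the past of a vertex $v$ contains a branch of capacity at least $r$ with probability at most $8\cp(v)/r$. The same bound holds for every transient Markov chain, reversible or not, and every excessive measure. Hence every ray in the past has finite capacity. We deduce that the trees are one-ended on every uniformly transient network, which answers a question of Hutchcroft. They are also one-ended under the anchored isoperimetric condition that gives transience, for every transient irreducible random walk on a finitely generated group that is not virtually cyclic, and on the product of any two infinite graphs. Finally, we determine up to constant factors the tails of the radius and volume of the past, and of the tree wired at the origin, in $\Z^3$.
\end{abstract}

\tableofcontents

\section{Introduction}
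\begin{center}
\emph{Networks are infinite, connected and locally finite, with positive conductances.\\ Markov chains have a countable state space and may be killed.}
\end{center}

The wired spanning forest of a network is the weak limit of the uniform spanning trees of large finite pieces whose exterior has been identified to one vertex. All its trees are infinite. One of the oldest questions about it is whether each tree has only one end.

Pemantle \cite{Pem} showed that this is so in $\Z^d$ for $2\le d\le4$. Benjamini, Lyons, Peres and Schramm \cite{BLPS} did the same for all transient Cayley graphs. Lyons, Morris and Schramm \cite{LMS} replaced symmetry by an isoperimetric condition somewhat stronger than uniform transience, and asked whether its anchored version would suffice \cite[Question 7.9]{LMS}. Hutchcroft \cite{Hut18} proved that it does under an additional integrability hypothesis. He asked in turn whether uniform transience is enough when the conductances are bounded below \cite[Section 7]{Hut18}.

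None of these results applies to the lattice with drift $\Gamma_d(\lambda)$. This is $\Z\times\Z^d$ with conductance $e^{\lambda\max(n,n')}$ between neighbours $(n,x)$ and $(n',x')$. Martinez Dibene \cite{MD} proved one-endedness there by three different arguments, for $d=1$, $d=2$ and $d\ge3$, and observed that the known general techniques fail because the conductances decay.

Here all of these theorems are derived from one inequality, which requires no symmetry, isoperimetry or reversibility.

\subsection{Basic definitions}
Let $p$ be a substochastic kernel on a countable set $V$. The missing mass is sent to a cemetery $\partial$. We write $S$ for the chain, $\PP^x$ for its law from $x$, and
\[
\tau_K=\inf\{n\ge0:S_n\in K\},\qquad \tau_K^+=\inf\{n\ge1:S_n\in K\}.
\]
The chain is \textbf{transient} if its Green's function $G(x,y)=\sum_n\PP^x(S_n=y)$ is finite on $V^2$.

A network with conductances $\mu(x,y)$ gives the chain $p(x,y)=\mu(x,y)/\mu(x)$, where $\mu(x)=\sum_y\mu(x,y)$. The \textbf{Dirichlet energy} of a function is $\D(f)=\sum\mu(x,y)(f(x)-f(y))^2$, each edge being counted once.

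A \textbf{path} is a finite sequence $\gamma=(\gamma_0,\dots,\gamma_k)$ of distinct vertices, and a \textbf{ray} is an infinite one. In a network, consecutive vertices must be adjacent. We also use $\gamma$ for the set of its vertices. We put $\tip\gamma=\gamma_k$ and write $\gamma^-$ for $\gamma$ without its tip, which is empty if $k=0$. A path \textbf{extends} $\gamma$ if it has $\gamma$ as an initial segment; equality is allowed. An \textbf{antichain} is a family of paths none of which extends another. An \textbf{end} of a tree is a class of rays of the tree, two rays being equivalent if they eventually merge.

\subsection{Wilson's algorithm}
Let the chain be transient and let $A\subset V$ be finite. Order $V$. From each vertex in turn, run an independent copy of the chain until it hits $A\cup\{\partial\}$ or a vertex already in the forest, or forever if it never does. Then add its chronological loop-erasure $\LE$ to the forest. This gives every $x\notin A$ one outgoing \textbf{arrow}. Call the result $\F_A$, and write $\F=\F_\varnothing$ and $\F_v=\F_{\{v\}}$. The \textbf{trajectory} of a vertex is obtained by following the arrows from it.

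On a transient network, $\F$ with its orientation forgotten is $\WSF$ \cite[Theorem 5.1]{BLPS}, and $\F_v$ is the forest with $v$ wired to infinity of \cite[Section 3]{LMS}.

When $V$ is finite, Wilson's theorem \cite{Wil}, \cite[Section 4.1]{LP} says that $\F_A$ takes each acyclic configuration of arrows with probability proportional to its \textbf{weight}, the product of $p(x,y)$ over its arrows $x\to y$. It also says that $\F_A$ is obtained from independent stacks of arrows by popping cycles in any order. The product form gives the following property.
\begin{description}
\item[$(\mathsf M)$] Condition on the arrows of a set $B$, and suppose that they all point into $A\cup B\cup\{\partial\}$. Then the other arrows are distributed as $\F_{A\cup B}$.
\end{description}

A path or ray $\gamma$ is \textbf{open} in a forest if the forest contains all the arrows $\gamma_i\to\gamma_{i-1}$. Thus open paths run against the arrows. The tips of the paths from $v$ that are open in $\F$ form the \textbf{past} $\Past_v$. The tips of those that are open in $\F_v$ form the \textbf{wired tree} $\T_v$.

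\subsection{Definition of capacity and summary of this paper}
A function $m:V\to[0,\infty)$ is an \textbf{excessive measure} if $\sum_xm(x)p(x,y)\le m(y)$ for all $y$. The \textbf{capacity} of a finite set $K$ is
\[
\cp(K)=\sum_{x\in K}e_K(x),\qquad e_K(x)=m(x)\,\PP^x(\tau_K^+=\infty).
\]
The capacity of an infinite set is the supremum over its finite subsets. On a network we take $m=\mu$ unless we say otherwise. Then $\cp(K)$ is the effective conductance to infinity, that is, the infimum of $\D(f)$ over finitely supported $f$ equal to $1$ on $K$.

In sect.~2 we prove the main result.

\begin{stmt}{Theorem}{2.8}
For every transient chain, excessive measure, vertex $v$ and $r>0$,
\[
\PP\big(\text{some path $\gamma$ from $v$ with $\cp(\gamma)\ge r$ is open in }\F_v\big)\le\frac{8\cp(v)}{r}.
\]
The same holds with $\F$ in place of $\F_v$.
\end{stmt}

The order $1/r$ is exact for $\F_v$ on every uniformly transient graph of bounded degree, by Theorems (2.10) and (3.2).

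In sect.~3 we turn to ends.

\begin{stmt}{Theorems}{3.1 and 3.5}
For a transient chain, almost surely every ray that is open in $\F$ has finite capacity. On any network, recurrent or transient, every tree of $\WSF$ is almost surely one-ended unless some function of finite energy equals $1$ on one ray and $0$ on another.
\end{stmt}

\begin{stmt}{Theorems}{3.2, 3.3, 3.4 and 3.6}
Almost surely every tree has one end in each of the following cases:
\begin{enumerate}
\item a network that is \textbf{uniformly transient}, meaning $\inf_x\cp(x)>0$;
\item a network with $\inf_x\mu(x)>0$ that satisfies an anchored $f$-isoperimetric inequality with $\int^\infty f^{-2}<\infty$;
\item a transient irreducible random walk on a finitely generated group that is not virtually cyclic;
\item the Cartesian product of two infinite, connected, locally finite graphs.
\end{enumerate}
\end{stmt}

Item (a) answers Hutchcroft's question, with no assumption on the conductances. Item (b) removes the additional hypothesis of \cite{Hut18}. For $f(t)=t^{1/2}\log^a(1+t)$, for instance, it covers $a>1/2$ where $a>1$ was needed. Item (c) contains $\Gamma_d(\lambda)$ for all $d$ at once. The decay of the conductances does no harm there, because we are free to take counting measure for $m$.

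In sect.~4 we show that the method gives sharp bounds below the critical dimension. Let $2-\alpha$ be the growth exponent of loop-erased random walk in $\Z^3$; it is known that $\frac13\le\alpha<1$ \cite{Shi,LS}. Write $\rad K=\sup_{x\in K}\norm x_\infty$.

\begin{stmt}{Theorem}{4.4}
In $\Z^3$, for $R,n\ge1$,
\begin{align*}
\PP(\rad\T_0\ge R)&\asymp R^{-1},&\PP(|\T_0|\ge n)&\asymp n^{-1/3},\\
\PP(\rad\Past_0\ge R)&\asymp R^{-1-\alpha},&\PP(|\Past_0|\ge n)&\asymp n^{-(1+\alpha)/3}.
\end{align*}
\end{stmt}

Li, Liu and Shiraishi \cite{LLS} recently identified these four exponents. Their upper bounds lose a factor $R^\varepsilon$ or $n^\varepsilon$.

\subsubsection{The interlacement method}
The closest earlier work is that of Hutchcroft \cite{Hut18,Hut20} and of Hutchcroft and Sousi \cite{HS}. They realise $\WSF$ as the stationary law of a process driven by random interlacements. The past of $v$ can grow only when $v$ is hit, and a branch is cut at a rate given by its capacity. We take from them this balance between growth and cutting, and from \cite{Hut20} the idea of turning it into a recursion over scales. The heuristic that a one-arm probability is inversely proportional to the capacity of a typical branch appears in \cite{HS}.

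In those papers the recursion is closed by counting vertices at a given depth and comparing the tree above each of them with a fresh wired tree. That step needs information about the graph, and it loses a factor in low dimensions. We instead condition on the whole branch already traversed, and weight the branch by the harmonic measure of its tip. These weights are conserved in the mean, and they are also the rates at which the trees above the tips can grow. The recursion therefore closes on every chain.

For a chain on a tree that can only step towards the root or die, $\T_v$ is a percolation cluster. In that case Theorem (2.8) is closely related to the capacity estimate of Lyons \cite{Lyo}.

\section{Capacity bounds}
In \S2.1 and \S2.2 the set $V$ is finite and the chain is transient, so it reaches $\partial$ almost surely.

Fix a vertex $v$ and a family $\A$ of paths from $v$. Unless we say otherwise, paths start at $v$. An extension $\gamma'$ of $\gamma$ is an \textbf{open extension} in $\F_\gamma$ if its part from $\tip\gamma$ onwards is open in $\F_\gamma$. Define
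\begin{align*}
q(\gamma)&=\PP(\gamma\text{ is open in }\F_v),\\
q(\gamma'\mid\gamma)&=\PP(\gamma'\text{ is an open extension in }\F_\gamma),\\
Q(\gamma)&=\PP(\text{some member of $\A$ is an open extension in }\F_\gamma).
\end{align*}
By $(\mathsf M)$, $q(\gamma')=q(\gamma)\,q(\gamma'\mid\gamma)$.

\subsection{Some properties of forests on a finite set}

\begin{stmt}{Proposition}{2.1}
For every path $\gamma$,
\begin{enumerate}
\item $\PP(\gamma\text{ is open in }\F)=q(\gamma)\,\PP^v(\tau_\gamma^+=\infty)\big/\PP^v(\tau_v^+=\infty)$;
\item $\PP(\text{some extension of $\gamma$ in $\A$ is open in }\F)\le\PP(\gamma\text{ is open in }\F)\,Q(\gamma)$.
\end{enumerate}
\end{stmt}
\begin{proof}
(a) Let $Z(A)$ be the normalising constant of $\F_A$, and let $p(\gamma)$ be the weight of the arrows that make $\gamma$ open. Then $q(\gamma)=p(\gamma)Z(\gamma)/Z(v)$.

A value of $\F$ in which $\gamma$ is open consists of these arrows, a value of $\F_\gamma$, and an arrow from $v$ to $\partial$ or to a vertex whose trajectory in $\F_\gamma$ ends at $\partial$. By Wilson's algorithm the total weight of such configurations is $p(\gamma)Z(\gamma)\PP^v(\tau_\gamma^+=\infty)$. The case $\gamma=(v)$ gives $Z(\varnothing)=Z(v)\PP^v(\tau_v^+=\infty)$, and (a) follows on dividing.

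(b) Condition on $\gamma$ being open and on the trajectory $\eta$ of $v$. By $(\mathsf M)$ the other arrows form $\F_{\gamma\cup\eta}$. An open path from $v$ meets $\eta$ only at $v$, since there are no cycles. So it suffices to couple $\F_{\gamma\cup\eta}$ and $\F_\gamma$ in such a way that every path from $\tip\gamma$ that is open in the first is open in the second.

Use the same stacks. First pop the cycles avoiding $\gamma\cup\eta$, which produces $\F_{\gamma\cup\eta}$. Then pop the remaining cycles avoiding $\gamma$. A vertex whose arrows lead to the root $\tip\gamma$ lies on no cycle, so its arrow is not popped in the second stage.
\end{proof}

Given a value of $\F_A$ and a walk stopped on hitting $A\cup\{\partial\}$, \textbf{update} the forest as follows. At every vertex visited before the walk stops, replace the arrow by the step with which the walk left that vertex for the last time. Times of last visit increase along the new arrows. Hence \emph{after the update, the trajectory of every visited vertex ends where the walk stopped.}

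The next fact is a form of the Markov chain tree theorem \cite{AT}, which also underlies the Aldous--Broder algorithm.

\begin{stmt}{Proposition}{2.2}
For every $w\in V$, updating $\F_A$ by an independent copy of the chain started at $w$ preserves its law.
\end{stmt}
\begin{proof}
We may assume $w\notin A$. Identify $A\cup\{\partial\}$ to one state $\rho$, keeping the different arrows into $\rho$ distinct. Give $\rho$ a single arrow, to $w$, of probability $1$.

Consider the following chain on pairs $(x,t)$, where $t$ is a spanning tree directed towards $x$. Choose an arrow $x\to y$ according to its probability, add it to $t$, delete the arrow out of $y$, and move the root to $y$.

The moves into a given pair $(y,t')$ correspond bijectively to the arrows $a$ out of $y$. Indeed, $t'+a$ has exactly one cycle, this cycle passes through $y$, and deleting its arrow into $y$ recovers the previous tree. The weight of that tree times the probability of the move is $\mathrm{weight}(t')\,p(a)$. Summing over $a$ shows that the weight is a stationary measure.

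From every state the root reaches $\rho$ almost surely. So the restriction of the weight to the trees rooted at $\rho$ is stationary for the first-return chain. One step of the first-return chain is the update.
\end{proof}

\subsection{A recursion along the branches}
Put $\sigma=m-mp\ge0$, so that $m=\sigma G$. Let $\PP^\sigma=\sum_w\sigma(w)\PP^w$, which is a finite measure. Decomposing at the last visit to $K$ gives
\[
\cp(K)=\PP^\sigma(\tau_K<\infty).\tag{2.3}
\]
In particular capacity is monotone and subadditive. Define the \textbf{harmonic measure of the tip} by
\[
H(\gamma)=\PP^\sigma\big(\tau_\gamma<\infty,\ S_{\tau_\gamma}=\tip\gamma\big).
\]
Then $H((v))=\cp(v)$, and (2.3) gives
\[
\cp(\gamma)\le\cp(\gamma^-)+H(\gamma).\tag{2.4}
\]

\begin{stmt}{Proposition}{2.5}
If $\LL$ is an antichain of extensions of $\gamma$, then
\[
\sum_{\gamma'\in\LL}q(\gamma'\mid\gamma)H(\gamma')\le H(\gamma).
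\]
\end{stmt}
\begin{proof}
Fix $w$. Let $E_w(\gamma')$ be the event that the trajectory of $w$ in $\F_\gamma$ ends at $\tip\gamma$, and that $\gamma$ followed by the reversed trajectory extends $\gamma'$. By $(\mathsf M)$ and Wilson's algorithm started at $w$,
\[
\PP(E_w(\gamma'))=q(\gamma'\mid\gamma)\,\PP^w\big(\tau_{\gamma'}<\infty,\ S_{\tau_{\gamma'}}=\tip\gamma'\big).
\]
The events $E_w(\gamma')$, $\gamma'\in\LL$, are disjoint subsets of $E_w(\gamma)$. Multiply by $\sigma(w)$ and sum over $w$.
\end{proof}

\begin{stmt}{Proposition}{2.6}
Let $\LL$ be an antichain of extensions of $\gamma$. Suppose that every extension of $\gamma$ in $\A$ extends a member of $\LL$. Then, for every $t\ge0$,
\[
Q(\gamma)\le tH(\gamma)+\sum_{\gamma'\in\LL}q(\gamma'\mid\gamma)\,e^{-t(\cp(\gamma')-\cp(\gamma))}\,Q(\gamma').
\]
\end{stmt}
\begin{proof}
Take $F$ with the law of $\F_\gamma$. Independently, take a Poisson process of walks with intensity $t\PP^\sigma$, listed in uniformly random order. Update $F$ by each walk in turn, stopping it on $\gamma\cup\{\partial\}$. By (2.2) the final forest $F'$ also has the law of $\F_\gamma$.

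Let $B$ be the event that some walk stops at $\tip\gamma$. Then $\PP(B)\le tH(\gamma)$.

Suppose that $B$ fails and that $\gamma''\in\A$ is an open extension in $F'$. In $F'$, the vertices of $\gamma''\setminus\gamma$ have trajectories ending at $\tip\gamma$. The vertices visited by the last stopped walk have trajectories ending elsewhere. So that walk did not visit $\gamma''\setminus\gamma$, and $\gamma''$ was an open extension before the last update. By backward induction, $\gamma''$ is an open extension in $F$, and none of the stopped walks visits $\gamma''\setminus\gamma$.

Thus, for some $\gamma'\in\LL$, both of the following events occur:
\begin{itemize}
\item some member of $\A$ that extends $\gamma'$ is an open extension in $F$;
\item no walk hits $\gamma'$ while avoiding $\gamma$.
\end{itemize}
They are independent. The first has probability $q(\gamma'\mid\gamma)Q(\gamma')$ by $(\mathsf M)$. The second has probability $e^{-t(\cp(\gamma')-\cp(\gamma))}$ by (2.3). A union bound finishes the proof.
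\end{proof}

\begin{stmt}{Proposition}{2.7}
Suppose $\cp(v)>0$. For every antichain $\LL$,
\[
\PP(\text{some member of $\LL$ is open in }\F_v)\ge\sum_{\gamma\in\LL}\frac{q(\gamma)H(\gamma)}{\cp(\gamma)}.
\]
\end{stmt}
\begin{proof}
Scale $\sigma$ to have mass one; this changes neither side. Update $\F_v$ successively by independent walks $S^1,\dots,S^n$ of law $\PP^\sigma$, obtaining $F^1,\dots,F^n$. By (2.2), $F^j$ has the law of $\F_v$ and is independent of $S^j_0$.

Let $E_{j,\gamma}$ be the event that the reversed trajectory of $S_0^j$ in $F^j$ extends $\gamma$, and that $S^{j+1},\dots,S^n$ avoid $\gamma$. By the formula in the proof of (2.5),
\[
\PP(E_{j,\gamma})=q(\gamma)H(\gamma)(1-\cp(\gamma))^{n-j}.
\]
On this event $\gamma$ is open in $F^n$, and $S^j$ is the last walk to hit $v$. So the events $E_{j,\gamma}$ with $j\le n$ and $\gamma\in\LL$ are disjoint. Sum their probabilities and let $n\to\infty$.
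\end{proof}

\subsection{Statement and proof of the upper bound}
We return to a countable $V$. For finite $U\subset V$, a superscript $U$ refers to the chain killed on leaving $U$. The restriction of $m$ to $U$ is excessive for this chain. As $U$ increases to $V$, two limits hold.

First, $\cp^U(K)$ decreases to $\cp(K)$ for finite $K$, directly from the definition.

Second, the arrows of $\F^U_A$ at any finite set of vertices converge in law to those of $\F_A$. To see this, run Wilson's algorithm with the same walks for all $U$. Each walk visits a finite set only finitely often. By induction on $k$, the first $k$ branches therefore agree with their limits on any given finite set once $U$ is large.

\begin{stmt}{Theorem}{2.8}
For every transient chain, excessive measure, vertex $v$ and $r>0$,
\[
\PP\big(\text{some path $\gamma$ from $v$ with $\cp(\gamma)\ge r$ is open in }\F_v\big)\le\frac{8\cp(v)}{r}.
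\]
The same holds with $\F$ in place of $\F_v$.
\end{stmt}
\begin{proof}
\textsc{Finite $V$.} Replacing $\sigma$ by $\sigma+\varepsilon$ increases every capacity, and by at most $\varepsilon|V|$. So we may assume $\sigma>0$ everywhere. Then $H(\gamma)\ge\sigma(\tip\gamma)>0$ for every $\gamma$.

Let $\A$ be the family of paths of capacity at least $r$. Put
\[
s(\gamma)=r-\cp(\gamma^-),\qquad M=\max_{\gamma:\,s(\gamma)>0}\frac{s(\gamma)Q(\gamma)}{H(\gamma)}.
\]
There are finitely many paths, so $M$ is finite. We claim that $M\le8$. Applied to $\gamma=(v)$, this is the bound for $\F_v$. The bound for $\F$ then follows from (2.1)(b).

Suppose that $M>8$. Let $\gamma$ attain the maximum and write $s=s(\gamma)$. Since $Q(\gamma)\le1$, we have $H(\gamma)<s/8$. By (2.4),
\[
\cp(\gamma)<r-\tfrac78s.
\]
Let $\LL$ consist of the minimal extensions of $\gamma$ of capacity at least $r-s/2$. It satisfies the hypothesis of (2.6). Each $\gamma'\in\LL$ is strictly longer than $\gamma$, so minimality gives $s(\gamma')>s/2$. Hence
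\[
Q(\gamma')\le\frac{2M}{s}H(\gamma'),\qquad\cp(\gamma')-\cp(\gamma)\ge\tfrac38s.
\]
Apply (2.6) with $t=4/s$, and then (2.5):
\[
Q(\gamma)\le\frac4sH(\gamma)+e^{-3/2}\,\frac{2M}{s}\sum_{\gamma'\in\LL}q(\gamma'\mid\gamma)H(\gamma')\le\big(4+2e^{-3/2}M\big)\frac{H(\gamma)}{s}.
\]
Since $2e^{-3/2}<\frac12$, this gives $M\le4+M/2$, a contradiction.

\textsc{Infinite $V$.} Take any finite family of paths of capacity at least $r$. Their capacities in a large finite set $U$ are also at least $r$. So one of them is open in $\F_v^U$ with probability at most $8\cp^U(v)/r$, and likewise in $\F^U$. Let $U$ increase to $V$, and then let the family increase to all such paths.
\end{proof}

\subsection{The lower bound on networks}
Consider a transient network with $m=\mu$. Let $\Lambda$ be the loop-erasure of the walk started at $v$. For finite $U$, the source $\sigma^U(w)$ is the total conductance from $w$ to $V\setminus U$. Reversing the walk then gives $H^U(\gamma)=e^U_\gamma(\tip\gamma)$. This converges to $e_\gamma(\tip\gamma)$, which we denote by $H(\gamma)$.

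Take a value of $\F_v^U$ and add an edge from the tree of $v$ to $V\setminus U$. This is a bijection onto the spanning trees of the network with $V\setminus U$ wired. It multiplies the product of conductances by the conductance of the added edge. The branch from $v$ to that edge becomes the path from $v$ to the wired vertex.

By the formula in the proof of (2.5), $q^U(\gamma)H^U(\gamma)$ is therefore proportional to the probability that this path in the uniform spanning tree extends $\gamma$. The case $\gamma=(v)$ identifies the constant. In the limit,
\[
q(\gamma)H(\gamma)=\cp(v)\,\PP(\Lambda\text{ extends }\gamma).\tag{2.9}
\]

\begin{stmt}{Theorem}{2.10}
On a transient network the following hold.
\begin{enumerate}
\item $\PP(\T_v\text{ is infinite})\ge\EE\big(\cp(v)/\cp(\Lambda)\big)$.
\item Suppose that $\cp(\Lambda)=\infty$ almost surely and that $b=\sup_x\cp(x)<\infty$. Then, for $r\ge\cp(v)$,
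\[
\frac{\cp(v)}{r+b}\le\PP\big(\text{some path $\gamma$ from $v$ with $\cp(\gamma)\ge r$ is open in }\F_v\big)\le\frac{8\cp(v)}r.
\]
\end{enumerate}
\end{stmt}
\begin{proof}
Pass to the limit in (2.7), first for finite antichains, and use (2.9). For every antichain $\LL$ we get
\[
\PP(\text{some member of $\LL$ is open in }\F_v)\ge\sum_{\gamma\in\LL}\frac{\cp(v)}{\cp(\gamma)}\,\PP(\Lambda\text{ extends }\gamma).
\]
For (a), take the paths with $n$ edges and let $n\to\infty$. For (b), take the minimal paths of capacity at least $r$. Each has capacity at most $r+b$, and $\Lambda$ extends one of them almost surely.
\end{proof}

\section{One-endedness}

\subsection{Transient chains}

\begin{stmt}{Theorem}{3.1}
Fix a transient chain and an excessive measure. Almost surely, every ray that is open in $\F$ has finite capacity. In particular, if there is no killing and every ray has infinite capacity, then almost surely every tree of $\F$ has one end.
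\end{stmt}
\begin{proof}
An open ray from $v$ of infinite capacity has open initial segments of arbitrarily large capacity. By (2.8) this has probability zero, and there are countably many $v$.

Without killing, every trajectory is a ray, and any two trajectories in the same tree merge. Every vertex has only one outgoing arrow. So once a ray of the tree takes a step against an arrow, all its later steps are against arrows. A ray that is not a trajectory therefore has an open tail.
\end{proof}

There is a partial converse on networks. If $\cp(\Lambda)<\infty$ with positive probability, then $\T_v$ is infinite with positive probability by (2.10)(a). By \cite[Proposition 3.1]{LMS}, $\WSF$ then has, with positive probability, two edge-disjoint rays from $v$. Thus infinite capacity of all rays is sufficient for one-endedness, and infinite capacity of the loop-erased walk is necessary.

\subsection{Uniform transience and anchored isoperimetry}

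\begin{stmt}{Theorem}{3.2}
On a uniformly transient network, every infinite set has infinite capacity, and almost surely every tree of $\WSF$ has one end.
\end{stmt}
\begin{proof}
Let $c=\inf_x\cp(x)$. Every finitely supported $f$ satisfies $c\sup_xf(x)^2\le\D(f)$. Let $\mathbf D_0$ be the Hilbert space obtained by completing these functions in the norm $\D^{1/2}$. The inequality shows that evaluation at a vertex is continuous on $\mathbf D_0$, and that every element of $\mathbf D_0$ tends to zero at infinity.

Suppose that an infinite set $K$ has finite capacity. Take finite sets $K_n$ increasing to $K$, and finitely supported $f_n$ with $f_n=1$ on $K_n$ and $\D(f_n)\le\cp(K)+1$. A weak limit point of $(f_n)$ in $\mathbf D_0$ equals $1$ on $K$, which is impossible. Now apply (3.1).
\end{proof}

Write $\mu(K)=\sum_{x\in K}\mu(x)$, and let $\mu(\partial_EK)$ be the total conductance of the edges leaving $K$.

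\begin{stmt}{Theorem}{3.3}
Let $f:(0,\infty)\to(0,\infty)$ be nondecreasing, with $\int_1^\infty f(t)^{-2}dt<\infty$. Consider a network with $\inf_x\mu(x)>0$. Suppose that $\mu(\partial_EK)\ge f(\mu(K))$ for every finite connected $K$ containing a fixed vertex $o$. Then almost surely every tree of $\WSF$ has one end.
\end{stmt}
\begin{proof}
We use the level-set argument of \cite{LMS}, \cite[Chapter 6]{LP}. Let $A\ni o$ be finite and connected, and let $U\supset A$ be finite. Let $g$ be the voltage of the unit current from $A$ to $V\setminus U$. It vanishes outside $U$ and equals $R=1/\cp^U(A)$ on $A$.

For $0<t\le R$, the set $K_t=\{g\ge t\}$ contains $A$ and is connected, by the maximum principle. Suppose that $\mu(K_t)\ge s$. The edges leaving $K_t$ have total conductance at least $f(s)$, and they carry total current $1$, all of it outwards. Those across which $g$ drops by more than $2/f(s)$ thus have total conductance at most $f(s)/2$. Considering the outer endpoints of the others, we get
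\[
\mu\big(K_{t-2/f(s)}\big)\ge s+f(s)/2\qquad\text{whenever }t>2/f(s).
\]
Put $s_0=\mu(A)$ and $s_{k+1}=s_k+f(s_k)/2$. Since $s_k\to\infty$ and $\mu(U)<\infty$, iteration from $t=R$ gives $R\le\sum_k2/f(s_k)$.

If $f(s_{k+1})\le2f(s_k)$, the $k$th term is at most $16\int_{s_k}^{s_{k+1}}f^{-2}$. The other terms decrease geometrically and add up to at most $4/f(s_0)$. Letting $U$ increase to $V$,
\[
\frac1{\cp(A)}\le\frac4{f(\mu(A))}+16\int_{\mu(A)}^\infty\frac{dt}{f(t)^2}.
\]
So the network is transient, and every infinite connected set containing $o$ has infinite capacity. Any ray can be joined to $o$ by finitely many vertices. By subadditivity it has infinite capacity, and (3.1) applies.
\end{proof}

\subsection{Random walks on groups}

\begin{stmt}{Theorem}{3.4}
Consider a transient irreducible random walk on a finitely generated group that is not virtually cyclic. No symmetry or moment condition is assumed. Then almost surely every tree of $\F$ has one end.
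\end{stmt}
\begin{proof}
The kernel is doubly stochastic, so we may take $m\equiv1$. Let $N$ be the number of visits to a finite set $K$. For the chain killed outside a finite $U\supset K$, we have $\EE^\sigma N=|K|$ and $\EE^\sigma N^2\le2\sum_{x,y\in K}G(x,y)$. By (2.3) and the Cauchy--Schwarz inequality, and after letting $U$ increase,
\[
\cp(K)\ge|K|^2\Big/\Big(2\sum_{x,y\in K}G(x,y)\Big).
\]
Let $o$ be the identity, and suppose that $G(o,x)\to0$ as $x\to\infty$. Then every infinite set contains $n$ points such that $G(x,y)\le1/n$ for any two distinct ones. These points have capacity at least $n/(2G(o,o)+2)$. So every infinite set has infinite capacity, and (3.1) applies.

The vanishing of $G$ at infinity is classical, and we recall the reason. By Gromov's theorem, the group either has at least cubic growth or contains $\Z^2$ with finite index.

In the first case, the isoperimetric inequality of \cite{CSC} and the heat kernel bound of \cite{MP}, which does not need reversibility, give $\sup_xp_n(o,x)\le Cn^{-3/2}$ for the lazy walk. Each $p_n(o,\cdot)$ vanishes at infinity, and hence so does their sum.

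In the second case, the walk observed on $\Z^2$ is transient and irreducible. Its Green's function vanishes at infinity by the renewal theorem \cite[Section 24]{Spi}. Irreducibility carries this to each of the finitely many cosets.
\end{proof}

The network random walk of $\Gamma_d(\lambda)$ is a transient irreducible random walk on $\Z^{d+1}$. So (3.4) contains the three one-endedness theorems of \cite{MD}.

\subsection{Arbitrary networks}
For sets of vertices $A$ and $B$, let $\C(A,B)$ be the infimum of $\D(f)$ over all $f$ equal to $1$ on $A$ and to $0$ on $B$. It is the supremum of $\C(A',B')$ over finite $A'\subset A$ and $B'\subset B$. This follows by truncating the functions to $[0,1]$, taking a pointwise limit and using Fatou's lemma.

\begin{stmt}{Theorem}{3.5}
Consider a network, recurrent or transient, in which $\C(\xi,\eta)=\infty$ for any two disjoint rays $\xi$ and $\eta$. Then almost surely every tree of $\WSF$ has one end.
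\end{stmt}
\begin{proof}
Fix a vertex $o$ and an exhaustion $(U_n)$. Let $T_n$ be the uniform spanning tree with $V\setminus U_n$ wired, and let $\eta_n$ be its path from $o$ to the wired vertex. By compactness, $(T_n,\eta_n)$ converges in law along a subsequence, in the sense of finite sets of edges and finite initial segments. In the limit $(T,\eta)$, the forest $T$ has law $\WSF$, and $\eta$ is a ray of $T$ from $o$.

Fix a path $\zeta$ from $o$ to some vertex $v$. For $k$ larger than the length of $\zeta$, let $E_{k,r}$ be the event that
\begin{itemize}
\item $\eta$ does not extend $\zeta$, and
\item $T$ contains a path made of $\zeta$ followed by a path $\gamma$ from $v$ with $k$ edges, such that $\C(\gamma,\eta[0,k])\ge r$.
\end{itemize}
This event depends on finitely many coordinates.

Suppose it holds for $(T_n,\eta_n)$, with $n$ large. Then $v\notin\eta_n$, and $\gamma$ is open when $T_n$ is directed towards the wired vertex. By $(\mathsf M)$, given $\eta_n$, the rest of $T_n$ is the forest $\F$ of the walk killed on $\eta_n\cup(V\setminus U_n)$. The measure $\mu$ is excessive for this killed walk. The corresponding capacity of $\gamma$ is $\C(\gamma,\eta_n\cup(V\setminus U_n))\ge r$, and that of $v$ is at most $\mu(v)$. So (2.8) gives $\PP(E_{k,r})\le8\mu(v)/r$ for large $n$, and hence in the limit.

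If the tree of $o$ has two ends, it contains a ray from $o$ other than $\eta$. Let $\zeta$ be the part of this ray up to its first vertex $v$ outside $\eta$, and let $\xi$ be the part from $v$ onwards. Then $\xi$ is disjoint from $\eta$, so $\C(\xi,\eta)=\infty$. Hence, for every $r$, the event $E_{k,r}$ holds for all large $k$. For each $\zeta$ this has probability zero, by Fatou's lemma. There are countably many choices of $o$ and $\zeta$.
\end{proof}

\begin{stmt}{Theorem}{3.6}
On the Cartesian product of two infinite, connected, locally finite graphs, with unit conductances, almost surely every tree of $\WSF$ has one end.
\end{stmt}
\begin{proof}
Fix a root in each factor. Let $\Sigma_i$ be the set of pairs for which the larger of the two distances to the roots equals $i$. Choose a pair $(a_i,b_i)$ for which both distances equal $i$.

Any point of $\Sigma_i$ is joined to $(a_i,b_i)$ inside $\Sigma_i$ in at most $4i$ steps. To do this, hold fixed a coordinate at distance $i$, and move the other one through its root to its target. Then move the first coordinate in the same way.

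Any two rays both meet $\Sigma_i$ for all large $i$. By the Cauchy--Schwarz inequality, a function equal to $1$ on one ray and to $0$ on the other has energy at least $1/(8i)$ inside $\Sigma_i$. The sets $\Sigma_i$ are disjoint, so its energy is infinite. Now apply (3.5).
\end{proof}

The condition in (3.5) is not claimed to be necessary. One-endedness is not preserved by rough isometries \cite{Hut18}, so no condition on the coarse geometry can characterise it.

\section{The past and the wired tree in $\Z^3$}
In this section the network is $\Z^3$ with unit conductances, and $v=0$. We write $\norm\cdot$ for the supremum norm and $\mathrm B(x;r)$ for its closed balls. Let $\LL_r$ be the finite antichain of paths from $0$ that stop at their first vertex of norm $r$. Let $\Lambda_r$ be the initial segment of $\Lambda$ that belongs to $\LL_r$. The letters $c$ and $C$ denote positive absolute constants.

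We use the Harnack inequality and the following standard estimates \cite{Law}.
\begin{itemize}
\item $G(x,y)\asymp(1+\norm{x-y})^{-1}$ and $\cp(\mathrm B(0;r))\le Cr$ for $r\ge1$.
\item In a box with sides of order $\ell$, the killed Green's function is at least $c/\ell$ between points whose distance to the boundary is of order $\ell$.
\item If $r<\norm z\le R$, the walk from $z$ avoids $\mathrm B(0;r)$ forever with probability at least $c(\norm z-r)/R$.
\end{itemize}

\subsection{Two estimates on capacity}

\begin{stmt}{Proposition}{4.1}
Let $K$ and $\pi$ be disjoint finite sets, and let $h(x)=\PP^x(\tau_K=\infty)$. Then
\[
\cp(K\cup\pi)-\cp(K)\ge\cp(\pi)\,\min_\pi h^2.
\]
\end{stmt}
\begin{proof}
Put $g=G/6$ and $e=e_{K\cup\pi}$. The kernel $g$ is symmetric, and $\PP^x(\tau_A<\infty)=\sum_{y\in A}g(x,y)e_A(y)$ for finite $A$. It follows that $\cp(K)=\sum_{x\in K\cup\pi}e(x)(1-h(x))$. So the left side equals $\sum_{x\in\pi}e(x)h(x)$. In the same way,
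\[
\sum_{y\in\pi}e(y)=\sum_{x\in\pi}e_\pi(x)\sum_{y\in\pi}g(x,y)e(y).
\]
The inner sum is the probability that the last visit to $K\cup\pi$ of the walk from $x$ is in $\pi$. It is therefore at least $h(x)$.
\end{proof}

The next estimate is a variant of the hittability estimates of Sapozhnikov and Shiraishi \cite{SS}. Its first two steps follow the reflection argument of Masson \cite{Mas}. The last two follow the second-moment argument of Lyons, Peres and Schramm \cite{LPS}.

\begin{stmt}{Proposition}{4.2}
There exist $c_0>0$ and $\ell_0$ with the following property. Let $r\ge1$ and $\ell\ge\ell_0$ be integers, and let $\gamma\in\LL_r$. Let $\pi$ be the part of $\Lambda$ from $\tip\Lambda_r$ until it first reaches distance $3\ell$ from that vertex. Then
\[
\PP\big(\cp(\pi)\ge c_0\ell\ \big|\ \Lambda_r=\gamma\big)\ge c_0.
\]
\end{stmt}
\begin{proof}
Change coordinates so that $\tip\gamma=0$ and $\gamma\subset\{z_1\le0\}$. Put $h(z)=\PP^z(\tau_\gamma=\infty)$. By the domain Markov property \cite[Section 7.3]{Law}, the continuation of $\Lambda$ is $\LE(X)$, where $X$ is the walk from $0$ conditioned on $\tau_\gamma^+=\infty$. Let $Y$ be an independent walk from $y=(5\ell,0,0)$ conditioned on $\tau_\gamma=\infty$. Outside $\gamma$, both walks step from $z$ to a neighbour $z'$ with probability $h(z')/(6h(z))$.

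\medskip\noindent\textsc{Step 1.} The function $h$ is positive and harmonic on $\{z_1\ge1\}$. By the Harnack inequality,
\[
h\asymp h(y)\quad\text{on}\quad W=\{z:z_1\ge\ell/2,\ \norm z\le12\ell\}.
\]
For $z\in\mathrm B(0;3\ell)$, let $z'\in W$ be its mirror image in the plane $\{z_1=4\ell\}$. Run walks from $z$ and $z'$ as mirror images until they meet, and together afterwards. The second walk cannot hit $\gamma$ before they meet, so $h(z)\le h(z')$. Hence $h\le Ch(y)$ on $\mathrm B(0;3\ell)$.

\medskip\noindent\textsc{Step 2.} Let $\theta$ be the first time that a walk has norm $\ell$. For $z\in\mathrm B(0;\ell)$, let $\varphi(z)$ be the probability that simple random walk from $z$ has first coordinate $\ell$ at time $\theta$. Then $\varphi(0)=1/6$.

We claim that $\varphi(z)\le1/6$ whenever $z_1\le0$. By the strong Markov property we may assume $z_1=0$. In continuous time the three coordinates are independent. The exit time of a coordinate from $(-\ell,\ell)$ is stochastically largest when it starts at $0$. This proves the claim.

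By the strong Markov property at $\tau_\gamma^+$, the walk from $0$ conditioned on $\tau_\gamma^+\le\theta$ is on the face $\{z_1=\ell\}$ at time $\theta$ with probability at most $1/6$. Conditioned on $\tau_\gamma^+>\theta$, it is therefore on that face with probability at least $1/6$. The law of $X_\theta$ is this last conditional law, reweighted by $h$. By Step 1, $X_\theta$ lies on the face $\{z_1=\ell\}$ with probability at least $c$.

\medskip\noindent\textsc{Step 3.} Let $T$ be the first time that $X$ has norm $3\ell$. Put $D=\mathrm B((2\ell,0,0);\ell/2)$ and
\[
I=\#\{(k,n):k<T,\ X_k=Y_n\in D\}.
\]
Between points of $W$, the Green's function of the conditioned walk is at most $CG$. It is at least $c$ times the Green's function of simple random walk killed outside $W$, and the same comparison holds with both walks killed outside any smaller box.

Use Step 2 and the box $\{z_1>\ell/2,\ \norm z<3\ell\}$. They show that the expected number of visits of $X$ to any $z\in D$ before time $T$ is at least $c/\ell$. The same lower bound holds for the visits of $Y$.

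Both walks enter $\mathrm B((2\ell,0,0);\ell)\subset W$, if at all, at distance at least $\ell/2$ from $D$. So both expected total numbers of visits to $z$ are at most $C/\ell$. By the Markov property,
\[
\EE I\ge c\ell,\qquad\EE I^2\le\sum_{z,z'\in D}\frac{C}{\ell^2(1+\norm{z-z'})^2}\le C\ell^2.
\]

\medskip\noindent\textsc{Step 4.} For a pair $(k,n)$ counted by $I$, put $\beta=\LE(X[0,k])$. Let $i$ be the least index with $\beta_i\in X[k,\infty)$, and let $j$ be the least index with $\beta_j\in Y[n,\infty)$. Given $X[0,k]$ and $Y[0,n]$, these indices are independent and identically distributed. So $j\le i$ with conditional probability at least $1/2$.

Let $J\le I$ count the pairs with $j\le i$. Then
\[
\PP(J>0)\ge\frac{(\EE J)^2}{\EE J^2}\ge\frac{(\EE I)^2}{4\,\EE I^2}\ge c.
\]
The segment $\beta[0,i]$ is never erased after time $k$, and all its vertices have norm less than $3\ell$. It is therefore part of $\pi$. Hence $Y$ hits $\pi$ when $J>0$.

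On the other hand, by Step 1 and because $y$ is at distance at least $2\ell$ from $\pi$,
\[
\PP(Y\text{ hits }\pi\mid X)\le C\,\PP^y(\tau_\pi<\infty)\le C\cp(\pi)/\ell.
\]
So $\EE\cp(\pi)\ge c\ell$. Since $\cp(\pi)\le C\ell$ always, the proposition follows.
\end{proof}

\subsection{The main theorem}
Propositions (2.1) and (2.6) remain true in $\Z^3$ when $\A$ and $\LL$ are finite, because all their terms converge as $U$ increases to $\Z^3$.

\begin{stmt}{Proposition}{4.3}
Let $R\ge2$ be a power of two, and take $\A=\LL_R$. Then $Q(\gamma)\le CH(\gamma)/R$ for every $\gamma\in\LL_{R/2}$.
\end{stmt}
\begin{proof}
For $w=1,2,4,\dots,R/2$, put
\[
u_w=\max_{\gamma\in\LL_{R-w}}Q(\gamma)/H(\gamma).
\]
The tip of such a path has a neighbour outside $\mathrm B(0;R-w)$. So $H(\gamma)\ge c/R$ and $u_w\le CR$.

Apply (2.6) to the extensions of $\gamma\in\LL_{R-w}$ that belong to $\LL_{R-w/2}$. By (2.9), $q(\gamma'\mid\gamma)H(\gamma')/H(\gamma)$ is the conditional probability that $\Lambda_{R-w/2}=\gamma'$ given $\Lambda_{R-w}=\gamma$. With $\Delta=\cp(\Lambda_{R-w/2})-\cp(\Lambda_{R-w})$, we obtain
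\[
u_w\le t+u_{w/2}\max_{\gamma\in\LL_{R-w}}\EE\big(e^{-t\Delta}\ \big|\ \Lambda_{R-w}=\gamma\big).\tag{$\ast$}
\]

Fix $N$ with $(1-c_0)^N\le1/32$, and put $\ell=\lfloor w/(24N)\rfloor$. Let $w_0$ be a power of two such that $\ell\ge\ell_0$ for $w\ge w_0$, and assume $w\ge w_0$. Put $r_j=R-3w/4+3\ell j$ for $0\le j\le N$. Then $r_N<R-w/2$.

For $j<N$, let $\pi_j$ be the piece defined in (4.2) with $r=r_j$. It is contained in $\Lambda_{r_{j+1}}$ and determined by it. Applying (4.2) successively, some $\pi_j$ has capacity at least $c_0\ell$ with conditional probability at least $31/32$.

All vertices of $\pi_j$ have norm at least $R-7w/8$. So a walk from any of them avoids $\gamma$ with probability at least $cw/R$. By (4.1), $\Delta\ge cw^3/R^2$ with conditional probability at least $31/32$.

Take $t=CR^2/w^3$, with $C$ so large that $e^{-t\Delta}\le1/32$ on this event. Then $(\ast)$ becomes
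\[
u_w\le\frac{CR^2}{w^3}+\frac{u_{w/2}}{16}\qquad(w_0\le w\le R/2).
\]
Iterating from $w=R/2$ gives
\[
u_{R/2}\le\frac CR\sum_{j\ge0}\Big(\frac8{16}\Big)^j+CR\Big(\frac{w_0}R\Big)^4\le\frac{C}R.
\]
The finitely many values $R\le w_0$ are covered by the bound $u_w\le CR$.
\end{proof}

For the past we need two known estimates.
\begin{description}
\item[$(\mathsf{E1})$] Stop $\Lambda$ and an independent simple random walk from $0$ when they leave the Euclidean ball of radius $n$. The probability that the walk avoids the stopped $\Lambda$ at all positive times is $\asymp n^{-\alpha}$. This is \cite[Corollary 1.3]{LS}, combined with the comparison of escape probabilities in \cite[Section 6.2]{Shi}.
\item[$(\mathsf{E2})$] $\PP(x\in\Past_0)\asymp\norm x^{-1-\alpha}$ for $x\ne0$. See \cite[Lemma 3.1]{LLS}.
\end{description}

\begin{stmt}{Theorem}{4.4}
Let $(\mathfrak X,\kappa)$ be either $(\T_0,1)$ or $(\Past_0,1+\alpha)$. Then, for $R,n\ge1$,
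\[
\PP(\rad\mathfrak X\ge R)\asymp R^{-\kappa},\qquad\PP(|\mathfrak X|\ge n)\asymp n^{-\kappa/3}.
\]
\end{stmt}
\begin{proof}
\textsc{Upper bounds.} We may assume that $R\ge2$ is a power of two. By (4.3) and (2.9),
\[
\PP(\rad\T_0\ge R)\le\sum_{\gamma\in\LL_{R/2}}q(\gamma)Q(\gamma)\le\frac CR\sum_{\gamma\in\LL_{R/2}}q(\gamma)H(\gamma)=\frac{C\cp(0)}R.
\]
For the past we also use (2.1) and $(\mathsf{E1})$:
\[
\PP(\rad\Past_0\ge R)\le\sum_{\gamma\in\LL_{R/2}}q(\gamma)\frac{e_\gamma(0)}{\cp(0)}Q(\gamma)\le\frac CR\,\EE\big(e_{\Lambda_{R/2}}(0)\big)\le CR^{-1-\alpha}.
\]
A set of $n\ge2$ vertices has radius at least $cn^{1/3}$. The upper bounds on the volume follow.

\medskip\noindent\textsc{Lower bounds.} We have $\PP(x\in\mathfrak X)\ge c\norm x^{-\kappa}$ for $x\neq0$. For $\Past_0$ this is $(\mathsf{E2})$. For $\T_0$ it holds because $\PP(x\in\T_0)=\PP^x(\tau_0<\infty)$. This already gives the lower bounds on the radius.

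Now sum over $x\in\mathrm B(0;R)$, and use the upper bound on the volume together with $\kappa<3$:
\begin{align*}
cR^{3-\kappa}\le\EE|\mathfrak X\cap\mathrm B(0;R)|&\le\EE\min(|\mathfrak X|,n)+(2R+1)^3\,\PP(|\mathfrak X|\ge n)\\
&\le Cn^{1-\kappa/3}+(2R+1)^3\,\PP(|\mathfrak X|\ge n).
\end{align*}
Take $R=\lceil Ln^{1/3}\rceil$, with $L$ so large that the first term on the right is at most half of the left side. Then $\PP(|\mathfrak X|\ge n)\ge cn^{-\kappa/3}$.
\end{proof}

\end{document}
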